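\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,hyperref}

\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\scO}{\mathscr O}
\newcommand{\af}{\mathfrak a}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cf}{\mathfrak c}
\newcommand{\lf}{\mathfrak l}
\newcommand{\mf}{\mathfrak m}
\newcommand{\pf}{\mathfrak p}
\newcommand{\sk}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
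\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The mixing conjecture at the optimal scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mixing conjecture of Michel and Venkatesh for Heegner points of fundamental discriminant holds down to the smallest scale at which it can be true. On a product of two spheres, a joint packet of discriminant $-D$ whose shift has minimal norm $q$ equidistributes in almost all pairs of caps of radius $\max(D^{-1/8+\varepsilon},q^{-1/2+\varepsilon})$, and neither exponent can be improved. The result extends to all quaternion algebras over $\Q$, uniformly in their discriminant. The error term is a negative power of $q$ plus $\exp(-c\log D/\log\log D)$. In place of GRH and the Ramanujan conjecture we use a zero-free half-plane for one quadratic Dirichlet $L$-function, which a recent preprint supplies for every discriminant. The main new tool is a version of Linnik's basic lemma for joint packets that is valid at all scales.
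\end{abstract}

\maketitle

\section{Introduction}

Let $d>3$ be square-free with $d\not\equiv 7\pmod 8$. The sphere of radius $\sqrt d$ carries $d^{1/2+o(1)}$ integer points. After the work of Linnik \cite{Li}, their directions were shown to equidistribute by Duke \cite{Du} and Golubeva--Fomenko \cite{GF}. This theorem has two well-known refinements. One asks how small a cap may be if it is typically to contain the expected number of points. The other, the mixing conjecture of Michel and Venkatesh \cite{MV}, asks whether a point and its translate by a given ideal class become independent. Here we combine the two questions and determine the scale down to which independence holds.

\subsection{Mixing in shrinking caps}

Let $\Gamma$ be the subgroup of index two in ${\rm SO}_3(\Z)$, and let $\mu$ be the uniform probability measure on $\cS^2=\Gamma\backslash S^2$. The images of the integer points in $\cS^2$ form one or two torsors under the class group of $E=\Q(\sqrt{-d})$; see \cite{EMV}. Let $H$ be one of them, let $[\sk]$ be an ideal class, and let $q$ be the least norm of an integral ideal in $[\sk]$. The mixing conjecture says that the pairs $(x,[\sk].x)$, $x\in H$, equidistribute in $\cS^2\times\cS^2$ as $q\to\infty$.

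Suppose we test this on products $\cB(y_1,r)\times\cB(y_2,r)$ of two balls of radius $r$. There are two obstructions. First, about $r^{-4}$ of these boxes are disjoint, while there are only $d^{1/2+o(1)}$ pairs. Second, the pairs lie on a Hecke correspondence of degree $q^{1+o(1)}$, whose $r$-neighbourhood has measure at most $q^{1+o(1)}r^2$. Hence almost all boxes are empty if $r<d^{-1/8-\varepsilon}$ or $r<q^{-1/2-\varepsilon}$. We show that there is no other obstruction.

Our proof needs many small split primes. We fix $\sigma_0\in[1/2,1)$ and assume throughout that the quadratic character $\chi_E$ of $E$ satisfies
\begin{equation}\tag{Z}\label{Z}
L(z,\chi_E)\neq0\qquad\text{for }\operatorname{Re}z>\sigma_0 .
\end{equation}
This follows from GRH. By the main theorem of the preprint \cite{OA}, it holds for every $E$ with $\sigma_0=7/8$. With that theorem, all our results are unconditional.

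\begin{theorem}[Main Theorem, first version]\label{thm:sphere}
Assume \eqref{Z}. For every $\varepsilon>0$ there is $c>0$ with the following property. Suppose that
\[
\max\big(d^{-1/8+\varepsilon},\,q^{-1/2+\varepsilon}\big)\le r\le 1,
\]
and put $\Theta=q^{-c}+\exp(-c\log d/\log\log d)$. Then, for all $(y_1,y_2)\in\cS^2\times\cS^2$ outside a set of measure $O(\Theta)$,
\[
\#\{x\in H: x\in\cB(y_1,r),\ [\sk].x\in\cB(y_2,r)\}=(1+O(\Theta))\,|H|\,\mu(\cB(y_1,r))\,\mu(\cB(y_2,r)).
\]
The constants depend only on $\varepsilon$ and $\sigma_0$.
\end{theorem}

\subsection{Previous results}

Write $-D$ for the discriminant of $E$. Ellenberg, Michel and Venkatesh \cite{EMV} proved the mixing conjecture for $q\le D^{1/2-\varepsilon}$ when a fixed prime splits in $E$. Khayutin \cite{Kh} treated all $q$, given two fixed split primes and no Siegel zeros, by means of the joinings theorem of Einsiedler and Lindenstrauss \cite{EL}.

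Blomer, Brumley and Khayutin \cite{BBK} obtained a rate for all $q$. They assume GRH, and also the Ramanujan conjecture if the quaternion algebra is indefinite. For test functions in the discrete spectrum their error term is
\begin{equation}\label{eq:BBK}
q^{-1/2+\varepsilon}+q^{1/2}D^{-1/4+\varepsilon}\quad(q\le D^{1/2-\varepsilon}),\qquad\quad (\log D)^{-1/18+\varepsilon}\quad(q\ge D^{1/2-\varepsilon}).
\end{equation}
Almost all ideal classes lie in the second range. There \eqref{eq:BBK} only allows the radius to shrink like a power of $\log D$. Blomer, Brumley and Radziwi\l\l\ \cite{BBR} studied the related problem for two different algebras, under a zero-free condition weaker than \eqref{Z}.

The work closest to ours is that of K.-S.~Kim \cite{Ki}, who deduces the mixing conjecture from \cite{OA}, for orders of any conductor and including the continuous spectrum. His theorem is qualitative, and both the algebra and the test function are fixed.

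For a single factor, equidistribution in almost all sets of optimal size has been studied for residue classes under Linnik's condition \cite{EMV}, for caps under the Lindel\"of hypothesis \cite{BRS}, and for thin annuli \cite{HR}.

\subsection{More general formulation}

Theorem \ref{thm:main} below applies to every quaternion algebra over $\Q$, including the split one, at maximal level and for fundamental discriminants. It allows different scales in the two factors, and the algebra may vary with $D$. The admissible range is optimal in all of these parameters. For fixed test functions, the theorem replaces the second bound in \eqref{eq:BBK} by $\exp(-c\log D/\log\log D)$.

One expects the error term to be a negative power of $q$ in all ranges. We do not prove this. In particular, for fixed test functions the first, conditional, bound in \eqref{eq:BBK} remains stronger than ours.

\section{Overview of proof}

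\subsection{Linnik's method}
We follow the pattern of Linnik's method as presented in \cite{EMV}. The joint packet is invariant under the class group, so we may average the test function over its translates by all divisors of a product $\mf$ of small split primes. This device is used for the mixing problem in \cite{Ki}. The averaged function is small outside a set whose measure is a negative power of $D$ (Section \ref{sec:LD}). It remains to show that the packet does not concentrate on such a set.

For this we cut the product of the two surfaces into small boxes, and prove that very few points lie in boxes containing many more points than the two obstructions force (Proposition \ref{prop:basic}). Close pairs in joint packets have been counted by Diophantine methods by W.~Kim, Wieser and Yang \cite{KWY} and in \cite{Ki}. The latter count separates the points when each factor is cut into slightly fewer than $D^{1/2}$ pieces. We need to do so with $D^{1/4}$ pieces, and our argument is indirect.

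\subsection{The joint basic lemma}
Suppose that many points lie in overfull boxes, and let $A$ be the union of these boxes. Translation by an ideal $\bb$ of norm $b$ moves a point to one of its roughly $b^2$ Hecke neighbours in the product. Since $A$ is sparse, the Rankin--Selberg bound shows that only about $b$ of these neighbours lie in $A$. On the other hand, the divisor bound shows that the points of one box leave it in at least about $b$ different directions.

The two estimates match. This forces the set of directions that stay in $A$ to be approximately invariant under translation by a second ideal. Now the generic directions form about $b$ torsors under the ring class group of conductor $b$, and a sparse subset of that group cannot be approximately invariant under small ideals. So only a few torsors matter.

The torsor in question is the reduction modulo $\bb$ of an invariant $\zeta\in E^\times$ attached to two points of the same box. Varying $\bb$, as in Gallagher's larger sieve \cite{Ga}, we find that one value of $\zeta$ occurs very often. But pairs with a given value of $\zeta$ are either very rare or close to each other on a Hecke correspondence of level at least $q$, and there they can be counted. This gives a contradiction. The argument can be viewed as a finite analogue of the principle of \cite{EL} that a joining of deficient entropy is algebraic.

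\subsection{Conventions}
We write $X\lessapprox Y$ if $X\ll_{\varepsilon'}D^{\varepsilon'}Y$ for all $\varepsilon'>0$. Implied constants may depend on $\sigma_0$ and on the fixed parameters $\varepsilon,\eta,\kappa$. They never depend on the algebra, the field, the shift or the test function.

\section{Quaternionic varieties and Heegner points}

\subsection{Quaternionic varieties}\label{sec:varieties}
Let $B$ be a quaternion algebra over $\Q$ with reduced norm $\nr$, let $d_B$ be the product of its ramified primes, and put $\bG=\mathbf{PB}^\times$. Let $E\subset B$ be an imaginary quadratic field of discriminant $-D<-4$, with ring of integers $\scO=\Z[\theta]$ and class number $h$. It defines a torus $\bT\subset\bG$. Choose a maximal order $R\supset\scO$. Let $K_f$ and $K_T$ be the images of $\widehat R^\times$ and $\widehat\scO^\times$ in $\bG(\A_f)$, and put $K_\infty=\bT(\R)$. Any Heegner datum $(\iota,g)$ of fundamental discriminant in the sense of \cite{BBK} takes this form once the compact subgroup is conjugated by $g$.

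We have $\bT(\A_f)\cap K_f=K_T$, $\bT(\Q)\cap K_T=1$ and $\Pic(\scO)=\bT(\Q)\backslash\bT(\A_f)/K_T$. We fix a set $\cC\subset\bT(\A_f)$ of representatives and identify it with $\Pic(\scO)$.

By an \emph{Eichler order} we mean a completed Eichler order $\cR$ with $\widehat\scO\subset\cR\subset\widehat R$. If $\cR$ has level $N$, we call the image $U$ of $\cR^\times$ in $K_f$ a \emph{group of level $N$}, and put
\[
Y_U=\bG(\Q)\backslash\bG(\A)/K_\infty U,\qquad Y=Y_{K_f}.
\]
We write $[g]$ for the class of $g$ and $\mu$ for the probability measure induced by Haar measure.

The space $\bG(\R)/K_\infty$ is a sphere or a pair of hyperbolic planes. We give it, and hence $Y_U$, the metric of curvature $\pm1$. Distinct components are at infinite distance. Put
\[
\Omega_r=\{g\in\bG(\R):\dist(gK_\infty,K_\infty)\le r\}.
\]
The area of $Y_U$ is $\asymp\psi(N)\prod_{p\mid d_B}(p-1)$, where $\psi(N)=N\prod_{p\mid N}(1+1/p)$. A closed ball $\cB(y,r)\subset Y_U$ with $r\ll1$ has area $\ll r^2$. It has area $\gg r^2$ if $B$ is a division algebra, or if $B$ is split and $y$ lies over a point of the modular surface of height $\ll1/r$. The constants are absolute. Indeed, in the definite case the projective unit groups have order at most $12$. In the indefinite case traces are integers, so a non-trivial unit with a conjugate close to the identity is parabolic.

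\subsection{Split primes}\label{sec:split}
By \eqref{Z} and the explicit formula, $\sum_{n\le x}\chi_E(n)\Lambda(n)\ll x^{\sigma_0}\log^2(Dx)$. So for large $D$, with $A_0=3/(1-\sigma_0)$,
\begin{equation}\label{eq:split}
\#\{x<p\le2x: p\text{ splits in }E\}\gg x/\log x\qquad\big((\log D)^{A_0}\le x\le D\big).
\end{equation}
This remains true if $O(\log D)$ primes are discarded. We also have $h=D^{1/2+o(1)}$. We make no other use of \eqref{Z}.

Call an ideal $\bb$ \emph{simple} if it is a product of split primes of distinct norms. Let $b$ be its norm. For a prime $\lf\mid\bb$ of norm $\ell$, identify $R_\ell$ with ${\rm Mat}_2(\Z_\ell)$ so that $x\in E$ becomes ${\rm diag}(x_\lf,x_{\bar\lf})$. Put $\varpi_\lf={\rm diag}(\ell,1)\in\bT(\Q_\ell)$ and $\varpi_\bb=\prod_{\lf\mid\bb}\varpi_\lf$. For $t\in\cC$ we denote the class of $t\varpi_\bb$ by $\bb t$. The order $\cR(\bb)=\widehat R\cap\varpi_\bb\widehat R\varpi_\bb^{-1}$ defines a group $U(\bb)$ of level $b$. The set of \emph{$\bb$-directions} is
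\begin{equation}\label{eq:dir}
\mathbb P_\bb=K_f/U(\bb)\simeq\prod_{\lf\mid\bb}\mathbb P^1(\scO/\lf),\qquad (g_{ij})\mapsto g_{12}/g_{22}.
\end{equation}
We always represent directions by elements supported at the primes dividing $b$. An element $u\in K_T$ acts on $\mathbb P_\bb$ as multiplication by $u/\bar u$. This action is transitive on $(\scO/\bb)^\times\subset\mathbb P_\bb$, and the stabilizers there are the image of $(\widehat\Z+b\widehat\scO)^\times$.

\subsection{The shifting element}
For $\sigma\in\bT(\A_f)$, let $n(\sigma)$ be the part prime to $d_B$ of the norm of the primitive integral ideal attached to $\sigma$. A prime dividing $D$ divides $n(\sigma)$ at most once. For $p\nmid d_B$ we have $R_p\simeq{\rm End}_{\Z_p}(\scO_p)$, and the quotient of $\scO_p$ by a primitive ideal is cyclic. Hence $\widehat R\cap\sigma\widehat R\sigma^{-1}$ has level $n(\sigma)$. At a split prime the $\bT(\Q_p)$-conjugates of $R_p$ form a line in the Bruhat--Tits tree, and an edge of this line together with its translate by $j$ spans a segment of length $|j|+1$. So if $\mf$ is simple of norm $M$, then
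\begin{equation}\label{eq:level}
\cR(\mf)\cap\sigma\cR(\mf)\sigma^{-1}\ \text{ is an Eichler order of level }Mn(\sigma).
\end{equation}

Now fix $s\in\bT(\A_f)$. The joint Heegner period of a function $\varphi$ on $Y\times Y$ is
\[
P(\varphi;s)=\frac1h\sum_{t\in\cC}\varphi([t],[ts]).
\]
From now on we define
\[
q=\min_{\tau\in\bT(\Q)}n(\tau s)\le D^{1/2}.
\]
The least norm of an integral ideal in the class of $s$ lies between $q$ and $\gcd(d_B,D)\,q$. So for fixed $B$ this agrees with the earlier definition up to a bounded factor. The period depends only on the class of $s$, and we may assume that $n(s)=q$ and $s_p=1$ for $p\nmid qd_B$. The joint packet then lies on a Hecke correspondence of degree $\psi(q)$, which carries the probability measure
\[
\mu_s^\Delta(\varphi)=\int_{\bG(\Q)\backslash\bG(\A)}\varphi([g],[gs])\,{\rm d}g .
\]

\subsection{Hecke eigenvalues}
Let $U$ have level $N$. Since $\nr(\cR^\times)=\widehat\Z^\times$, the only character in $L^2(Y_U)$ is the constant function. By the Jacquet--Langlands correspondence, the other constituents $\pi$ come from newforms of level dividing $Nd_B$, or from unitary Eisenstein series. For $(n,Nd_B)=1$, the self-adjoint Hecke operator $T_n$ acts on $\pi$ by $n^{1/2}\lambda_\pi(n)$. For simple $\bb$ with $(b,N)=1$ we have $T_bf(g)=\sum_{\xi\in\mathbb P_\bb}f(g\xi\varpi_\bb)$.

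For Eisenstein series, and by Deligne's theorem for definite $B$, $|\lambda_\pi(n)|$ is bounded by the divisor function. For Maass newforms of level $N'$ and spectral parameter $t_\pi$ we use the following known bounds, valid for $X\ge1$:
\begin{align}
|\lambda_\pi(p)|&\le2p^{7/64},\label{eq:KS}\\
\sum_{n\le X}|\lambda_\pi(n)|^2&\ll_\varepsilon X\big(XN'(1+|t_\pi|)\big)^\varepsilon,\label{eq:RS}\\
\sum_{\pi:\,|t_\pi|\le X}|\lambda_\pi(n)|^2&\ll_\varepsilon(N'X^2+n^{1/2})(nN'X)^\varepsilon\qquad\text{for }(n,N')=1.\label{eq:Kuz}
\end{align}
The first is due to Kim and Sarnak \cite{KS}. The second is the uniform Rankin--Selberg bound \cite{Iw,Mo}. The third is a standard consequence of the Kuznetsov formula and Weil's bound, see \cite[Lemma 12]{BM}, with the harmonic weights removed by \eqref{eq:RS}.

\section{The main theorem}

\subsection{Statement}
Let $0<\rho_1\le\rho_2\le1$. We say that $\varphi\colon Y\times Y\to\mathbb C$ has \emph{scale} $(\rho_1,\rho_2)$ if $|\varphi|\le1$ and $\varphi$ is $\rho_i^{-1}$-Lipschitz in the $i$-th variable. The ordering of the scales is no restriction, since exchanging the factors replaces $s$ by $s^{-1}$. Put
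\[
J_i=d_B\,\rho_i^{-2}.
\]
This is roughly the area of $Y$ divided by that of a disc of radius $\rho_i$.

\begin{theorem}[Main Theorem, detailed version]\label{thm:main}
Assume \eqref{Z} and let $0<\varepsilon<1/2$. There is $c>0$ such that the following holds for all $\varphi$ of scale $(\rho_1,\rho_2)$, with ${\rm err}(D)=\exp(-c\log D/\log\log D)$.
\begin{enumerate}
\item If $J_1\min(J_2,q)\le D^{1/2-\varepsilon}$, then $P(\varphi;s)=\mu_s^\Delta(\varphi)+O({\rm err}(D))$.
\item If $J_1J_2\le D^{1/2-\varepsilon}$, then
\[
P(\varphi;s)=\int_{Y\times Y}\varphi\,{\rm d}(\mu\times\mu)+O\big(q^\varepsilon(J_2/q)^{1/4}+{\rm err}(D)\big).
\]
\end{enumerate}
The constant $c$ and the implied constants depend only on $\varepsilon$ and $\sigma_0$.
\end{theorem}

For fixed $B$ and fixed cuspidal Hecke eigenforms $f_1,f_2$, part (1) and \eqref{eq:KS} give, in the whole range of $q$,
\[
P(f_1\otimes f_2;s)\ll_{B,f_1,f_2,\varepsilon}q^{-1/2+7/64+\varepsilon}+{\rm err}(D).
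\]

Part (2) gives equidistribution when $J_1J_2\le D^{1/2-\varepsilon}$ and $J_2\le q^{1-\varepsilon}$. Both conditions are sharp. To see this, take
\[
\varphi(x_1,x_2)=\max_{t\in\cC}\Big(1-\max\Big(\frac{\dist(x_1,[t])}{\rho_1},\frac{\dist(x_2,[ts])}{\rho_2}\Big)\Big)_+ .
\]
This function has scale $(\rho_1,\rho_2)$, and $P(\varphi;s)=1$. It is supported in $h$ boxes. Also, for each $x_1$, the function $\varphi(x_1,\cdot)$ is supported within $2\rho_2$ of the $\psi(q)$ points that correspond to $x_1$. Hence
\[
\int\varphi\,{\rm d}(\mu\times\mu)\ll_\varepsilon d_B^{\varepsilon}\min\Big(\frac h{J_1J_2},\frac{\psi(q)}{J_2}\Big).
\]
So equidistribution fails if $J_1J_2\ge D^{1/2+\varepsilon}$ or $J_2\ge q^{1+\varepsilon}$.

\subsection{Consequences}

\begin{cor}\label{cor:balls}
Assume \eqref{Z}. Let $B$ be a division algebra and let $J_1J_2\le D^{1/2-\varepsilon}$. Writing $\cB_i=\cB(y_i,\rho_i)$, we have
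\[
\iint\Big|\frac{\#\{t\in\cC:[t]\in\cB_1,\ [ts]\in\cB_2\}}{h\,\mu(\cB_1)\mu(\cB_2)}-1\Big|\,{\rm d}\mu(y_1)\,{\rm d}\mu(y_2)\ll q^\varepsilon(J_2/q)^{1/4}+{\rm err}(D).
\]
\end{cor}

\begin{proof}
Let $v(y_1,y_2)$ be the sign of the expression inside the absolute value, and put
\[
\varphi(x_1,x_2)=\iint v(y_1,y_2)\frac{\mathbf 1_{\cB_1}(x_1)\mathbf 1_{\cB_2}(x_2)}{\mu(\cB_1)\mu(\cB_2)}\,{\rm d}\mu(y_1)\,{\rm d}\mu(y_2).
\]
The left-hand side equals $P(\varphi;s)-\int\varphi$. Balls of radius $\rho\le1$ have area $\asymp\rho^2$, and for $u\le\rho$ the set $\{y:|\dist(x,y)-\rho|\le u\}$ has area $\ll\rho u$. So $\varphi$ is a bounded multiple of a function of scale $(\rho_1,\rho_2)$, and Theorem \ref{thm:main}(2) applies.
\end{proof}

For the Hamilton quaternions, $Y=\cS^2$ and $H$ is a packet $\{[t]:t\in\cC\}$. Theorem \ref{thm:sphere} follows from Corollary \ref{cor:balls}, with $\varepsilon/4$ in place of $\varepsilon$, and Markov's inequality.

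Next let $B$ be ramified at $p$ and $\infty$. The components of $Y$ correspond to the supersingular elliptic curves in characteristic $p$. For a suitable embedding of $E$, the map sending $t$ to the component of $[t]$ describes the reduction of curves with complex multiplication by $\scO$; see \cite{ALMW}. Taking $\varphi$ locally constant and $\rho_1=\rho_2=1$ gives the following.

\begin{cor}
Assume \eqref{Z}, and let $p\le D^{1/4-\varepsilon}$ be inert in $E$. Choose an elliptic curve $C$ with complex multiplication by $\scO$ uniformly at random, and reduce the pair $(C,[\sk].C)$ at a fixed place above $p$. The resulting distribution differs from the product of two Eichler mass distributions by $O(q^\varepsilon(p/q)^{1/4}+{\rm err}(D))$ in total variation.
\end{cor}

\subsection{Cells and the joint basic lemma}\label{sec:cells}
Fix $0<\eta<1/10$ and let $D$ be large. Let $U$ have level $N$, and assume that
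\begin{equation}\label{eq:ranges}
N,d_B\le D,\qquad D^{-1}\le r_1,r_2\le D^{-\eta}.
\end{equation}
Put $V_i=Nd_Br_i^{-2}$, $s_1=1$ and $s_2=s$.

Call a point of $Y_U$ \emph{thick} unless $B$ is split and it lies over a point of height greater than $D^\eta$. Let $\cC_0$ be the set of $t\in\cC$ for which $[t]$ and $[ts]$ are thick. The Heegner point of a reduced form with leading coefficient $a$ has height $\sqrt D/2a$, and each $a$ occurs $\lessapprox1$ times. Hence
\begin{equation}\label{eq:cusp}
|\cC\smallsetminus\cC_0|\lessapprox hD^{-\eta}.
\end{equation}

Choose a maximal $r_i$-separated set $\mathcal N_i$ of thick points. By \S\ref{sec:varieties}, for $1\le j\le6$ the balls $\cB(y,jr_i)$, $y\in\mathcal N_i$, have bounded overlap and measure $V_i^{-1}D^{o(1)}$. Fix a lift $\tilde y\in\bG(\A)$ of each $y\in\mathcal N_i$. For $t\in\cC_0$ choose $y_i(t)\in\mathcal N_i$ within $r_i$ of $[ts_i]$, and then $\gamma_i(t)\in\bG(\Q)$ such that
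\begin{equation}\label{eq:u}
u_i(t):=\widetilde{y_i(t)}^{\,-1}\gamma_i(t)\,ts_i\in\Omega_{r_i}U .
\end{equation}
A \emph{cell} is a fibre of the map $(y_1,y_2)\colon\cC_0\to\mathcal N_1\times\mathcal N_2$. The next three sections prove the following result.

\begin{prop}[Joint basic lemma]\label{prop:basic}
Assume \eqref{Z} and \eqref{eq:ranges}, and let $U=U(\mf)$ with $\mf$ simple of norm $M$. For every $0<\kappa<1$ there is $\delta>0$ such that, for large $D$, at most $hD^{-\delta}$ elements of $\cC_0$ lie in cells of cardinality greater than
\[
D^\kappa\Big(1+\frac h{V_1V_2}+\frac h{q\max(V_1,V_2)}\Big).
\]
\end{prop}

\section{Counting coincidences}

Write $B=E\oplus Ej$ with $jx=\bar xj$ for $x\in E$, and decompose $\gamma=\gamma_++\gamma_-$ accordingly. Then $\nr\gamma=\nr\gamma_++\nr\gamma_-$ and
\begin{equation}\label{eq:pm}
(\theta-\bar\theta)\gamma_-=\theta\gamma-\gamma\theta,\qquad(\theta-\bar\theta)\gamma_+=\gamma\theta-\bar\theta\gamma,\qquad\nr(\theta-\bar\theta)=D.
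\end{equation}
When $\gamma$ and $\gamma_+$ are invertible, put
\[
m(\gamma)=D\,\frac{\nr\gamma_-}{\nr\gamma},\qquad\omega(\gamma)=\gamma_-\gamma_+^{-1}\in Ej .
\]
The definition of $m$ only needs $\gamma$ to be invertible. Both quantities are unchanged by scalars and make sense locally. For $x,x'$ in the torus we have
\begin{equation}\label{eq:omega}
m(x\gamma x')=m(\gamma),\qquad\omega(x\gamma x')=\frac x{\bar x}\,\omega(\gamma),\qquad\nr\omega(\gamma)=\frac{m(\gamma)}{D-m(\gamma)}.
\end{equation}
Since $\gamma=(1+\omega(\gamma))\gamma_+$, the element $\omega(\gamma)$ determines the coset $\gamma\bT(\Q)$.

If $x,y$ lie in an Eichler order of level $N$, then
\begin{equation}\label{eq:comm}
Nd_B\mid\nr(xy-yx).
\end{equation}
Indeed, for $p^e\,\|\,N$ the commutator is strictly triangular modulo $p^e$, and for $p\mid d_B$ the residue field of $R_p$ is commutative.

\subsection{One factor}
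Let $U$ have level $N$ and let $r\le D^{-\eta}$. A \emph{coincidence of radius $r$} is a triple $(t,t',\gamma)$ with $t\ne t'$ in $\cC$, $\gamma\in\bG(\Q)$, and $t^{-1}\gamma t'\in\Omega_{2r}U$. The next lemma is a form of Linnik's basic lemma. The parametrization by two ideals is the one of Gross and Zagier \cite{GZ}; compare \cite{Kh}.

\begin{lemma}\label{lem:one}
For every coincidence, $m=m(\gamma)$ is a non-zero multiple of $Nd_B$ with $|m|\le2Dr^2$. Each value of $m$ comes from $\lessapprox1$ coincidences.
\end{lemma}

\begin{proof}
Lift the elements of $\cC$ to finite ideles of $E$. Since $\A_f^\times=\Q^\times\widehat\Z^\times$, we can lift $\gamma$ to $B^\times$ so that the finite part $g$ of $t^{-1}\gamma t'$ lies in $\cR^\times$. By \eqref{eq:pm} and \eqref{eq:comm}, $m=\nr(\theta g-g\theta)/\nr g$ is divisible by $Nd_B$. If $m=0$, then $\gamma\in\bT(\Q)$ and so $t=t'$, which is excluded. If $\gamma$ moves the base point of $\bG(\R)/K_\infty$ by $2u\le2r$, then $|m|/D$ equals $\sin^2u$ or $\sinh^2u$. This gives the bound for $|m|$, and shows that $\gamma_+\ne0$.

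By \eqref{eq:pm}, $(\theta-\bar\theta)g_+$ generates an integral ideal $\cf_+$ of norm $D-m$. Write $R\cap Ej=\mathfrak jj$ with a fractional ideal $\mathfrak j$. Again by \eqref{eq:pm}, $(\theta-\bar\theta)g_-j^{-1}$ generates $\mathfrak j\cf_-$ with $\cf_-$ integral. The number ${\rm N}(\mathfrak j)\nr(j)$ is an integer, because the elements of $\mathfrak jj$ have integral norm. Hence ${\rm N}\cf_-$ divides $m$. So for given $m$ there are $\lessapprox1$ pairs $(\cf_+,\cf_-)$.

We have $g_+=t^{-1}t'\gamma_+$ and $g_-=t^{-1}\overline{t'}\gamma_-$. Thus $\cf_+$ and $\cf_-$ determine the classes of $t'/t$ and $tt'$. By genus theory this leaves $\lessapprox1$ pairs $(t,t')$. For each of them, $\gamma_+$ and $\gamma_-$ are determined up to sign.
\end{proof}

The lemma applies equally to the set of representatives $\cC s$. If $t\ne t'$ and $y_i(t)=y_i(t')$, then by \eqref{eq:u}
\begin{equation}\label{eq:g}
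g_i:=u_i(t)^{-1}u_i(t')=(ts_i)^{-1}\gamma_i\,(t's_i)\in\Omega_{2r_i}U,\qquad\gamma_i:=\gamma_i(t)^{-1}\gamma_i(t').
\end{equation}
This is a coincidence of radius $r_i$. Including the diagonal, the number of pairs with $y_i(t)=y_i(t')$ is therefore $\lessapprox h+D/V_i\lessapprox h(1+h/V_i)$. We deduce:

\begin{cor}\label{cor:one}
Let $X\ge1$ and $i\in\{1,2\}$. The fibres of $y_i$ with more than $X(1+h/V_i)$ elements contain $\lessapprox h/X$ elements in total.
\end{cor}

\subsection{Two factors}
Now let $U=U(\mf)$. For $t\neq t'$ in the same cell, define $g_i,\gamma_i$ by \eqref{eq:g} and put
\[
m_i(t,t')=m(\gamma_i),\qquad\zeta(t,t')=\omega(\gamma_2)\omega(\gamma_1)^{-1}\in E^\times .
\]
By \eqref{eq:omega}, at the finite places
\begin{equation}\label{eq:zeta}
\omega(g_2)=(\bar s/s)\,\zeta\,\omega(g_1).
\end{equation}

\begin{lemma}\label{lem:two}
\begin{enumerate}
\item Two distinct values of $\zeta$ are congruent units modulo $\bb$ for only $\lessapprox1$ ideals $\bb$.
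\item Each value of $\zeta$ is taken by $\lessapprox1+D/(q\max(V_1,V_2))$ pairs $(t,t')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cf_{i,\pm}$ be the ideals attached to $g_i$ in the proof of Lemma \ref{lem:one}. By \eqref{eq:zeta}, $(\bar s/s)\zeta$ generates $\cf_{2,-}\bar\cf_{1,+}(\cf_{1,-}\bar\cf_{2,+})^{-1}$. So $\zeta\scO$ is a quotient of two integral ideals of norm at most $D^3$. The difference of two distinct values therefore becomes, after multiplication by a positive integer, a non-zero element of $\scO$ of norm $D^{O(1)}$. The ideal $\bb$ must divide this element.

(2) Fix the value $\zeta$. By Lemma \ref{lem:one} it is enough to count the pairs $(m_1,m_2)$. By \eqref{eq:omega},
\[
\nr\zeta=\frac{m_2(D-m_1)}{m_1(D-m_2)}.
\]
Write this fraction as $x/y$ in lowest terms, so that $0<|x|,|y|\le2D^2$. If $x\ne y$, then
\[
\big((x-y)m_1+yD\big)\big((x-y)m_2-xD\big)=-xyD^2,
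\]
and the divisor bound leaves $\lessapprox1$ pairs $(m_1,m_2)$.

Suppose that $\nr\zeta=1$. Then $m_1=m_2=:m$. By Hilbert's Theorem 90, $\zeta=\tau/\bar\tau$ with $\tau\in E^\times$ depending only on $\zeta$. Thus $\omega(\gamma_2)=\omega(\tau\gamma_1)$, so $\gamma_2\in\tau\gamma_1\bT(\Q)$. With $\sigma=s\tau^{-1}$ we get $g_2\in\sigma^{-1}g_1\bT(\A_f)$ at the finite places. Put $\theta'=g_1\theta g_1^{-1}$. Then both $\theta'$ and $\sigma^{-1}\theta'\sigma=g_2\theta g_2^{-1}$ lie in $\cR(\mf)$. So $\theta$ and $\theta'$ lie in the order \eqref{eq:level}.

A direct computation gives $\theta'_-=(\bar\theta-\theta)g_{1,+}g_{1,-}/\nr g_1$, whence $\nr(\theta\theta'-\theta'\theta)=m(D-m)$. By \eqref{eq:comm},
\[
Q:=Mn(\sigma)d_B\quad\text{divides}\quad m(D-m).
\]
In particular $qMd_B\le Q\le2D^2$. Let $p^e\,\|\,Q$. If $p\nmid D$, then $m\equiv0$ or $D\pmod{p^e}$. If $p\mid D$, then $e=1$ and $p\mid m$. So $m$ lies in $\lessapprox1$ classes modulo $Q$. Since $|m|\le2D\min(r_1,r_2)^2$, the claim follows.
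\end{proof}

\section{Averages over split primes}\label{sec:averages}

We keep the notation of Proposition \ref{prop:basic} and put
\[
L=D^{\kappa/20},\qquad\nu=\lceil20/\kappa\rceil .
\]
Let $\mathcal P_1$ and $\mathcal P_2$ be the sets of split prime ideals whose norms do not divide $Mq$ and lie in $(L,2L]$ and $(2L,4L]$ respectively. Let $\mathcal I_i$ be the set of simple ideals that are products of two elements of $\mathcal P_i$. By \eqref{eq:split}, $|\mathcal P_i|\gtrapprox L$ and $|\mathcal I_i|\gtrapprox L^2$. We write $\Ex_\af$ and $\Ex_\bb$ for the averages over $\af\in\mathcal I_1$ and $\bb\in\mathcal I_2$.

\begin{lemma}\label{lem:hecke}
Let $f\colon Y_U\to[0,1]$ be $D$-Lipschitz with compact support, and suppose that $v=\mu(\{f>0\})\le L^{-2}$. Then $\Ex_\bb\|T_bf\|_2^2\lessapprox L^2v$.
\end{lemma}

\begin{proof}
The constant component of $f$ contributes $\ll L^4v^2\le L^2v$. We have $b\le16L^2$, and each $b$ is the norm of at most four ideals in $\mathcal I_2$. So by \eqref{eq:RS} the other components contribute $\ll D^{\varepsilon'}L^2\langle(1+\Delta)^{\varepsilon'}f,f\rangle$ for any $0<\varepsilon'<1$, where $\Delta\ge0$ is the Laplacian. By H\"older's inequality this inner product is at most
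\[
\|f\|_2^{2-2\varepsilon'}\big(\|f\|_2^2+\|\nabla f\|_2^2\big)^{\varepsilon'}\le(1+D^2)^{\varepsilon'}v.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:class}
\begin{enumerate}
\item Let $\cS\subset\Pic(\scO)$ have density $\beta$ and let $i\in\{1,2\}$. On average over $\cf\in\mathcal I_i$, the density of $\cS\cap\cf^{-1}\cS$ is at least $\beta^2-O(|\mathcal P_i|^{-1})$.
\item Let $\bb\in\mathcal I_2$, and let $\cS\subset\Pic(\Z+b\scO)$ have density at most $\beta$. Then
\[
\Ex_\af|\cS\cap\varpi_\af^{-1}\cS|\lessapprox(\beta^{1/\nu}+L^{-1})|\cS|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be the group in question, take $i=1$ in (2), and assume that $\cS\ne\emptyset$. For a character $\chi$ of $G$ put
\[
S(\chi)=\frac1{|\mathcal P_i|}\sum_{\pf\in\mathcal P_i}\chi(\varpi_\pf),\qquad p(\chi)=\frac1{|G||\cS|}\Big|\sum_{x\in\cS}\chi(x)\Big|^2 .
\]
Then $S(\chi)$ is real, as $\varpi_{\bar\pf}=\varpi_\pf^{-1}$. Also $\sum_\chi p(\chi)=1$ and $p(\chi)\le p(1)=|\cS|/|G|$. By Parseval's identity,
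\[
\frac1{|\mathcal I_i|}\sum_{\cf\in\mathcal I_i}|\cS\cap\varpi_\cf^{-1}\cS|=|\cS|\Big(\sum_\chi p(\chi)S(\chi)^2+O(|\mathcal P_i|^{-1})\Big).
\]
Keeping only the trivial character gives (1).

In (2), H\"older's inequality bounds the sum over $\chi$ by $(\beta\sum_\chi S(\chi)^{2\nu})^{1/\nu}$. A product of $2\nu$ elements of $\mathcal P_1$ that is trivial in $G$ is generated by an element of $\Z+b\scO$ of norm at most $(2L)^{2\nu}$. There are $\ll L^\nu+L^{2\nu}/(b\sqrt D)$ such elements. The second term dominates, because $L^\nu\ge D\gg b\sqrt D$. Since $|G|\le hb$, orthogonality gives
\[
\sum_\chi S(\chi)^{2\nu}\ll\frac{hb}{|\mathcal P_1|^{2\nu}}\cdot\frac{L^{2\nu}}{b\sqrt D}\lessapprox1.\qedhere
\]
\end{proof}

\section{Proof of the joint basic lemma}

Put $\delta=\kappa/(1000\nu)$, and suppose that Proposition \ref{prop:basic} fails for some large $D$.

\subsection{The overfull cells}
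Discard the cells that are contained in a fibre of $y_i$ with more than $D^{\kappa/2}(1+h/V_i)$ elements, for $i=1$ or $2$. By Corollary \ref{cor:one} this removes $\lessapprox hD^{-\kappa/2}$ elements. A dyadic decomposition now gives a number
\begin{equation}\label{eq:n}
n\ge D^\kappa\Big(1+\frac h{V_1V_2}+\frac h{q\max(V_1,V_2)}\Big)
\end{equation}
and a family $\mathcal H\subset\mathcal N_1\times\mathcal N_2$ of remaining cells, each with between $n$ and $2n$ elements, whose union $\cA$ satisfies
\[
|\cA|=\alpha h,\qquad\alpha\ge D^{-2\delta}.
\]
For $1\le j\le6$ let
\[
A_j=\bigcup_{(y_1,y_2)\in\mathcal H}\cB(y_1,jr_1)\times\cB(y_2,jr_2)\subset Y_U\times Y_U .
\]
Then $([t],[ts])\in A_1$ for $t\in\cA$, and $(\mu\times\mu)(A_6)\lessapprox h/(nV_1V_2)$.

A given $y_2$ occurs in at most $D^{\kappa/2}(1+h/V_2)/n\le D^{-\kappa/2}V_1$ elements of $\mathcal H$, and likewise with the indices exchanged. By bounded overlap, every slice of $A_6$ obtained by fixing one coordinate has measure $\lessapprox D^{-\kappa/2}=L^{-10}$.

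\subsection{Few directions stay in the overfull set}
For $\bb\in\mathcal I_2$ let $\cX_\bb$ be the quotient of $(\bT(\Q)\backslash\bT(\A_f))\times\mathbb P_\bb^2$ by the relations
\[
(tu,\xi_1,\xi_2)\sim(t,u\xi_1,u\xi_2)\qquad(u\in K_T).
\]
Since $\bT(\Q)\cap K_T=1$, each element has a unique representative with $t\in\cC$. The group $\bT(\A_f)$ acts on $\cX_\bb$ through the first coordinate. For $w\in(\scO/\bb)^\times$ let $\cX_\bb^w$ be the subset on which $\xi_1\in(\scO/\bb)^\times$ and $\xi_2=w\xi_1$. By \S\ref{sec:split}, the sets $\cX_\bb^w$ are disjoint torsors under $\Pic(\Z+b\scO)$, each of cardinality $\asymp hL^2$.

The map
\[
\partial\colon\cX_\bb\to Y_U\times Y_U,\qquad\partial(t,\xi_1,\xi_2)=([t\xi_1\varpi_\bb],[ts\xi_2\varpi_\bb]),
\]
is well defined. Put
\[
\cG_\bb=\{(t,\xi_1,\xi_2)\in\cX_\bb:t\in\cA,\ \partial(t,\xi_1,\xi_2)\in A_3\}.
\]

\begin{lemma}\label{lem:G}
We have $\Ex_\bb|\cG_\bb|\lessapprox hL^2$.
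\end{lemma}

\begin{proof}
Choose $F$ with $\mathbf 1_{A_5}\le F\le\mathbf 1_{A_6}$ that is $r_i^{-1}$-Lipschitz in the $i$-th variable. By definition,
\[
|\cG_\bb|=\sum_{t\in\cA}\big((T_b\otimes T_b)\mathbf 1_{A_3}\big)([t],[ts]).
\]
If a point moves by at most $2r_i$, so does each of its Hecke neighbours. Hence the term belonging to $t$ is at most $(T_b\otimes T_b)F(z)$ for every $z\in\cB(y_1(t),r_1)\times\cB(y_2(t),r_2)$. Average over $z$ in this box, on which $F=1$, and sum over $t$. Each cell has at most $2n$ elements and the boxes have bounded overlap, so
\[
|\cG_\bb|\lessapprox nV_1V_2\langle(T_b\otimes T_b)F,F\rangle\le nV_1V_2\big(\|(T_b\otimes1)F\|_2^2+\|(1\otimes T_b)F\|_2^2\big).
\]
Apply Lemma \ref{lem:hecke} to each slice of $F$ and integrate over the other variable. The average over $\bb$ of the last bracket is then $\lessapprox L^2(\mu\times\mu)(A_6)\lessapprox L^2h/(nV_1V_2)$.
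\end{proof}

Put $\beta=D^{-30\nu\delta}$. Let $W_\bb$ be the set of $w$ for which $\cG_\bb\cap\cX_\bb^w$ has density greater than $\beta$ in $\cX_\bb^w$, and let
\[
\cS_{\af,\bb}=\Big\{x\in\bigcup_{w\notin W_\bb}\cX_\bb^w:\ x\in\cG_\bb,\ \varpi_\af x\in\cG_\bb\Big\}.
\]
Lemma \ref{lem:G}, together with Lemma \ref{lem:class}(2) applied to each torsor with $w\notin W_\bb$, gives
\begin{equation}\label{eq:WS}
\Ex_\bb|W_\bb|\lessapprox\beta^{-1},\qquad\Ex_\af\Ex_\bb|\cS_{\af,\bb}|\lessapprox D^{-30\delta}hL^2 .
\end{equation}

\subsection{A random pair of points}
For $\af\in\mathcal I_1$, divide each cell into \emph{$\af$-cells} according to the images of the finite parts of $u_1(t)$ and $u_2(t)$ in $\mathbb P_\af$. Choose $\af\in\mathcal I_1$, $\bb\in\mathcal I_2$ and $t\in\cA$ uniformly and independently. Then choose $t'$ uniformly in the $\af$-cell $C$ that contains $t$. Thus $\bb$ is independent of $(\af,t,t')$.

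Let $g_i=u_i(t)^{-1}u_i(t')$. Its finite part lies in $U\cap U(\af)$. Let $\xi_i$ be its image in $\mathbb P_\bb$, and put $\Xi=(t,\xi_1,\xi_2)\in\cX_\bb$. Let $\cE_0$ be the event that $|C|\ge nL^{-5}$ and $t\ne t'$. On $\cE_0$ the invariants $m_1,m_2,\zeta$ of $(t,t')$ are defined. Let $\cE\subset\cE_0$ be the event that, in addition,
\[
\af t,\ \bb t',\ \af\bb t'\in\cA\qquad\text{and}\qquad\gcd\big(b,\,m_1m_2(D-m_1)(D-m_2)\big)=1 .
\]

\begin{lemma}\label{lem:random}
\begin{enumerate}
\item We have $\Prob(\cE)\gg D^{-12\delta}$.
\item On $\cE$, both $\Xi$ and $\varpi_\af\Xi$ lie in $\cG_\bb$, and $\Xi\in\cX_\bb^w$ with $w=\zeta\bmod\bb$.
\item We have $\Prob(\cE_0\text{ and }\Xi\in\cS_{\af,\bb})\lessapprox D^{-14\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cA_{\af,\bb}$ be the set of $x\in\cA$ with $\af x,\bb x,\af\bb x\in\cA$. Apply Lemma \ref{lem:class}(1) first to $\cA\cap\af^{-1}\cA$ and then, after Cauchy--Schwarz, to $\cA$. This shows that $\cA_{\af,\bb}$ has average density at least $\alpha^4/2$ in $\Pic(\scO)$. So $\Prob(t\in\cA_{\af,\bb})\ge\alpha^3/2$. Given $\af$, $\bb$ and $C$, the points $t,t'$ are independent and uniform in $C$. By Cauchy--Schwarz, both lie in $\cA_{\af,\bb}$ with probability at least $\alpha^6/4\ge D^{-12\delta}/4$.

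The remaining conditions fail with probability $\lessapprox L^{-1}$, which is negligible in comparison. Indeed, $\cA$ consists of $\ll L^4|\cA|/n$ $\af$-cells, so $\Prob(|C|<nL^{-5})\ll L^{-1}$. If $|C|\ge nL^{-5}\ge L^{15}$, then $t=t'$ with probability at most $L^{-15}$. Finally, on $\cE_0$ the integer $m_1m_2(D-m_1)(D-m_2)$ is non-zero, is independent of $\bb$, and has $O(\log D)$ prime factors.

(2) By \eqref{eq:g} we have $[t's_i\varpi_\bb]=[ts_ig_i\varpi_\bb]$. The finite components of $g_i$ away from $b$ commute with $\varpi_\bb$ and lie in $U$. So this point is within $2r_i$ of $[ts_i\xi_i\varpi_\bb]$. Since $\bb t'\in\cA$, we get $\partial\Xi\in A_3$, and hence $\Xi\in\cG_\bb$.

Next, $[t's_i\varpi_\af\varpi_\bb]=[t\varpi_\af s_i(\varpi_\af^{-1}g_i\varpi_\af)\varpi_\bb]$. The element $\varpi_\af^{-1}g_i\varpi_\af$ still lies in $\Omega_{2r_i}U$, because the finite part of $g_i$ lies in $U(\af)$. Its $\bb$-direction is still $\xi_i$. Since $\af t$ and $\af\bb t'$ lie in $\cA$, the same argument gives $\varpi_\af\Xi\in\cG_\bb$.

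Let $\lf\mid\bb$ and use the coordinates of \S\ref{sec:split}. For $g=(g_{ij})\in{\rm GL}_2(\Z_\ell)$ with non-zero diagonal entries,
\begin{equation}\label{eq:local}
\frac{m(g)}D=-\frac{g_{12}g_{21}}{\det g},\qquad\frac{D-m(g)}D=\frac{g_{11}g_{22}}{\det g},\qquad\omega(g)=\begin{pmatrix}0&g_{12}/g_{22}\\ g_{21}/g_{11}&0\end{pmatrix}.
\end{equation}
So on $\cE$ all entries of $g_1$ and $g_2$ at $\ell$ are units, and $\xi_1,\xi_2\in(\scO/\bb)^\times$. As $s_\ell=1$, the upper right entries in \eqref{eq:zeta} give $\xi_2\equiv\zeta\xi_1\pmod\lf$.

(3) Fix $\af$ and $t$ with $|C|\ge nL^{-5}$. For $\xi\in\mathbb P_\bb^2$ let $p_\bb(\xi)$ be the proportion of $t'\in C$ that give $(\xi_1,\xi_2)=\xi$. If $t'\ne t''$ give the same $\xi$, then the finite part of $u_1(t')^{-1}u_1(t'')$ lies in $U(\bb)$. By \eqref{eq:local}, $b$ then divides the non-zero integer $m_1(t',t'')$. The divisor bound yields
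\[
\Ex_\bb\sum_\xi p_\bb(\xi)^2\lessapprox|C|^{-1}+|\mathcal I_2|^{-1}\lessapprox L^{-2}.
\]
Apply Cauchy--Schwarz in the variables $(\af,\bb,t,\xi)$ and use \eqref{eq:WS}:
\[
\Prob(\cE_0\text{ and }\Xi\in\cS_{\af,\bb})^2\lessapprox L^{-2}\,\frac{\Ex_\af\Ex_\bb|\cS_{\af,\bb}|}{\alpha h}\lessapprox D^{-28\delta}.\qedhere
\]
\end{proof}

\subsection{Completing the proof of Proposition \ref{prop:basic}}
By Lemma \ref{lem:random}(2), on $\cE$ we have either $\Xi\in\cS_{\af,\bb}$ or $\zeta\bmod\bb\in W_\bb$. Parts (1) and (3) therefore give
\[
\Prob(\cE_0\text{ and }\zeta\bmod\bb\in W_\bb)\gg D^{-12\delta}.
\]
For $z\in E^\times$ put $p(z)=\Prob(\cE_0\text{ and }\zeta=z)$. Since $\cE_0$ and $\zeta$ are independent of $\bb$, the probability above equals $\Ex_\bb\sum_{w\in W_\bb}\sum_{z\equiv w\,(\bb)}p(z)$. By Cauchy--Schwarz, \eqref{eq:WS} and Lemma \ref{lem:two}(1),
\[
D^{-24\delta}\ll\Ex_\bb|W_\bb|\cdot\Ex_\bb\sum_{w\in(\scO/\bb)^\times}\Big(\sum_{z\equiv w\,(\bb)}p(z)\Big)^2\lessapprox\beta^{-1}\Big(\max_zp(z)+L^{-2}\Big).
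\]
The probability that $\cE_0$ holds and a given pair $(t,t')$ is chosen is at most $L^5/(\alpha hn)$. So Lemma \ref{lem:two}(2) and \eqref{eq:n} give
\[
p(z)\lessapprox\frac{L^5}{\alpha n}\Big(1+\frac h{q\max(V_1,V_2)}\Big)\le L^5D^{2\delta-\kappa}\le L^{-2}.
\]
Hence $D^{\kappa/10}=L^2\lessapprox D^{24\delta+30\nu\delta}\le D^{0.054\kappa}$. This is false for large $D$, and Proposition \ref{prop:basic} is proved.\qed

\section{Large deviations}\label{sec:LD}

Let $X=(\log D)^{A_0}$, and let $k$ be the largest even integer with $(2X)^k\le D^\eta$. Then
\begin{equation}\label{eq:k}
k\asymp\log D/\log\log D,\qquad X^k=D^{\eta+o(1)}.
\end{equation}
By \eqref{eq:split} there are split primes $\pf_1,\dots,\pf_k$ whose norms $p_j\in(X,2X]$ are distinct and prime to $q$. Put $\mf=\pf_1\cdots\pf_k$, an ideal of norm $M\le D^\eta$.

Let $U_0$ be a group of level $1$ or $q$, and let $d\in\{1,2\}$. Let $\Phi_0$ be a function on $Y_{U_0}^d$ of mean zero with $|\Phi_0|\le1$. View it as a function on $(\bG(\Q)\backslash\bG(\A))^d$, let $\bT(\A_f)$ act diagonally on the right, and define
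\[
\Phi_j(x)=\tfrac12\big(\Phi_{j-1}(x)+\Phi_{j-1}(x\varpi_{\pf_j})\big)\qquad(1\le j\le k).
\]
Then $\Phi_j$ is a function on $Y_{U_j}^d$, where $U_j=U_0\cap U(\pf_1\cdots\pf_j)$.

\begin{lemma}\label{lem:LD}
For large $D$, the set on which $|\Phi_k|>e^{-k/20}$ has measure at most $D^{-\eta/100}$.
\end{lemma}

\begin{proof}
Put $\lambda=X^{-1/4}$. For $\Psi\in L^2(Y_{U_{j-1}}^d)$ we have $\langle\Psi(\cdot\,\varpi_{\pf_j}),\Psi\rangle=(p_j+1)^{-d}\langle T_{p_j}^{\otimes d}\Psi,\Psi\rangle$. So by \eqref{eq:KS},
\begin{equation}\label{eq:gap}
|\langle\Psi(\cdot\,\varpi_{\pf_j}),\Psi\rangle|\le\Big|\int\Psi\Big|^2+\lambda\|\Psi\|_2^2 .
\end{equation}
Taking $\Psi=\Phi_{j-1}$ gives $\|\Phi_j\|_2^2\le((1+\lambda)/2)^j\le e^{-3j/5}$.

Let $F_j(a)$ be the measure of $\{|\Phi_j|>a\}$. If the mean of two numbers exceeds $a$ in absolute value, then one of them exceeds $3a/2$ or both exceed $a/2$. Applying \eqref{eq:gap} to the indicator function of $\{|\Phi_{j-1}|>a/2\}$, we obtain
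\[
F_j(a)\le2F_{j-1}(3a/2)+F_{j-1}(a/2)\big(F_{j-1}(a/2)+\lambda\big).
\]
If $j>k/2$ and $a\ge e^{-k/10}$, then Chebyshev's inequality gives $F_{j-1}(a/2)\le4e^{-k/10}\le\lambda$.

Define $u$ by $3^u=1/\lambda$, so that $u\to\infty$ with $D$. Put $S_j=\sup_{a>0}a^uF_j(a)\le1$. For $j>k/2$ and $a\ge e^{-k/10}$ we find
\[
a^uF_j(a)\le\big(2(2/3)^u+2\lambda2^u\big)S_{j-1}=4(2/3)^uS_{j-1}\le e^{-u/4}S_{j-1}.
\]
Hence $S_j\le\max(e^{-uk/10},e^{-u/4}S_{j-1})$ for $j>k/2$, and so $S_k\le e^{-uk/10}$. It follows that $F_k(e^{-k/20})\le e^{-uk/20}\le X^{-k/88}$. Now use \eqref{eq:k}.
\end{proof}

\section{Proof of the main theorem}

\subsection{Hecke correspondences at small scales}
Part (2) of Theorem \ref{thm:main} follows from part (1) and the next lemma.

\begin{lemma}\label{lem:corr}
If $\varphi$ has scale $(\rho_1,\rho_2)$, then $\mu_s^\Delta(\varphi)-\int\varphi\,{\rm d}(\mu\times\mu)\ll_\varepsilon q^\varepsilon(J_2/q)^{1/4}$.
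\end{lemma}

\begin{proof}
We may assume that $J_2\le q$. Put $\rho=\rho_2(J_2/q)^{1/4}$, so that $d_B\rho^{-2}=(J_2q)^{1/2}$. Let $\mathcal Tf(g)=\int_{K_f}f(gus)\,{\rm d}u$, with the probability measure on $K_f$. Expressing this double coset operator through the $T_n$, and noting that the components of $s$ at $p\mid d_B$ act by $\pm1$, we see that its eigenvalue on a non-trivial $\pi$ is at most
\begin{equation}\label{eq:eig}
q^{-1/2}\sum_{e^2\mid q}|\lambda_\pi(q/e^2)|
\end{equation}
in absolute value.

Choose a smooth non-negative radial function of integral one, supported in a disc of radius $\rho$, such that its supremum and the $L^1$-norm of its Laplacian are $O(\rho^{-2})$. Let $k_y(x)$ be the kernel, with respect to $\mu$, of the associated averaging operator on $Y$. Its eigenvalue on a Maass form is $\ll(1+\rho|t_\pi|)^{-2}$. Since
\[
\varphi(x,x')=\int\varphi(x,y)k_y(x')\,{\rm d}\mu(y)+O(\rho/\rho_2),
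\]
we have
\[
\Big|\mu_s^\Delta(\varphi)-\int\varphi\,{\rm d}(\mu\times\mu)\Big|\le\int_Y\|\mathcal T(k_y-1)\|_1\,{\rm d}\mu(y)+O(\rho/\rho_2).
\]
The integrand is at most $2$. So, if $B$ is split, the points of height greater than $1/\rho$ contribute $O(\rho)$. For all other $y$ we have $\|k_y\|_2^2\le\|k_y\|_\infty\ll d_B\rho^{-2}$.

We integrate $\|\mathcal T(k_y-1)\|_2^2$ over these $y$. The Eisenstein spectrum, or the whole spectrum if $B$ is definite, contributes $\ll q^{-1+\varepsilon}d_B\rho^{-2}$. For the Maass forms we extend the integral to all of $Y$ and apply \eqref{eq:eig} and \eqref{eq:Kuz} in dyadic ranges of $|t_\pi|$. They contribute $\ll q^{-1+\varepsilon}(d_B\rho^{-2}+q^{1/2})$. Both bounds are $\ll q^\varepsilon(J_2/q)^{1/2}$, and Cauchy--Schwarz completes the proof.
\end{proof}

\subsection{The two ranges}
We now prove Theorem \ref{thm:main}(1), and may assume that $D$ is large. Put
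\[
\eta=\varepsilon/10,\qquad\kappa=\eta/200,\qquad r_i=D^{-\eta}\rho_i .
\]
Let $\mf$ be as in Section \ref{sec:LD}. In each range we choose $d$, $U_0$ and $\Phi_0$, and apply \S\ref{sec:cells} with $U=U_0\cap U(\mf)$. The conditions \eqref{eq:ranges} hold because $J_1,q\le D^{1/2}$.

\smallskip
\emph{The small $q$ range: $qJ_1\le D^{1/2-\varepsilon/2}$.} Take $d=1$, $U_0=K_f\cap sK_fs^{-1}$ and
\[
\Phi_0(g)=\tfrac12\big(\varphi([g],[gs])-\mu_s^\Delta(\varphi)\big).
\]
This function is $\rho_1^{-1}$-Lipschitz. Put $z(t)=[t]\in Y_U$, and in this range let ``cell'' mean a fibre of $y_1$. The group $U$ has level $qM$, so $V:=V_1\le qJ_1D^{3\eta}\le h$. Corollary \ref{cor:one} shows that, for some $\delta>0$,
\begin{equation}\label{eq:light}
\text{all but $O(hD^{-\delta})$ elements of $\cC_0$ lie in cells of cardinality at most $3D^\kappa h/V$.}
\end{equation}

\smallskip
\emph{The large $q$ range: $qJ_1>D^{1/2-\varepsilon/2}$.} Here the hypothesis forces $J_1J_2\le D^{1/2-\varepsilon}$, and hence $q\ge J_2D^{\varepsilon/2}$. By Lemma \ref{lem:corr} we may replace $\mu_s^\Delta(\varphi)$ by $\int\varphi\,{\rm d}(\mu\times\mu)$ at the cost of $O(D^{-\varepsilon/10})$. Take $d=2$, $U_0=K_f$ and
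\[
\Phi_0=\tfrac12\Big(\varphi-\int\varphi\,{\rm d}(\mu\times\mu)\Big).
\]
Put $z(t)=([t],[ts])\in Y_U^2$. We have $V_i\le J_iD^{3\eta}$, so $V:=V_1V_2\le h$ and $V_2\le q$. Proposition \ref{prop:basic} now gives \eqref{eq:light} in this range too.

\subsection{Conclusion}
In both ranges it remains to bound the mean of $\Phi_0(z(t))$ over $t\in\cC$. Multiplication by $\pf_j$ permutes the class group, so this equals the mean of $\Phi_k(z(t))$.

Right translation by finite adeles commutes with the action of $\bG(\R)$. Hence $\Phi_k$, like $\Phi_0$, is $\rho_i^{-1}$-Lipschitz in its $i$-th variable. Call a cell \emph{bad} if it contains some $t$ with $|\Phi_k(z(t))|>2e^{-k/20}$. On the box $\prod_{i\le d}\cB(y_i(t),r_i)$ of a bad cell we then have
\[
|\Phi_k|>2e^{-k/20}-4D^{-\eta}>e^{-k/20}.
\]
These boxes have bounded overlap and measure $\gtrapprox1/V$. By Lemma \ref{lem:LD} there are $\lessapprox VD^{-\eta/100}$ bad cells. Those of cardinality at most $3D^\kappa h/V$ contain $\lessapprox hD^{-\eta/200}$ elements in total.

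Together with \eqref{eq:cusp} and \eqref{eq:light}, this shows that $|\Phi_k(z(t))|\le2e^{-k/20}$ for all but $O(hD^{-\delta'})$ elements $t\in\cC$, where $\delta'>0$ depends only on $\varepsilon$. Since $|\Phi_k|\le1$, we conclude from \eqref{eq:k} that
\[
\frac1h\sum_{t\in\cC}\Phi_0(z(t))\ll e^{-k/20}+D^{-\delta'}\ll\exp\Big(-c\frac{\log D}{\log\log D}\Big).
\]
This proves Theorem \ref{thm:main}.\qed

\begin{thebibliography}{ALMW}

\bibitem[ALMW]{ALMW} M. Aka, M. Luethi, Ph. Michel, A. Wieser, \emph{Simultaneous supersingular reductions of CM elliptic curves}, J. Reine Angew. Math. 786 (2022), 1--43.

\bibitem[BBK]{BBK} V. Blomer, F. Brumley, I. Khayutin, \emph{The mixing conjecture under GRH}, arXiv:2212.06280.

\bibitem[BBR]{BBR} V. Blomer, F. Brumley, M. Radziwi\l\l, \emph{Joint Linnik problems}, arXiv:2603.05609.

\bibitem[BM]{BM} V. Blomer, D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. 25 (2015), 453--516.

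\bibitem[BRS]{BRS} J. Bourgain, Z. Rudnick, P. Sarnak, \emph{Spatial statistics for lattice points on the sphere I: individual results}, arXiv:1606.05880.

\bibitem[Du]{Du} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. 92 (1988), 73--90.

\bibitem[EL]{EL} M. Einsiedler, E. Lindenstrauss, \emph{Joinings of higher rank torus actions on homogeneous spaces}, Publ. Math. IH\'ES 129 (2019), 83--127.

\bibitem[EMV]{EMV} J. Ellenberg, Ph. Michel, A. Venkatesh, \emph{Linnik's ergodic method and the distribution of integer points on spheres}, in: Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013, 119--185.

\bibitem[Ga]{Ga} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971), 77--81.

\bibitem[GF]{GF} E. P. Golubeva, O. M. Fomenko, \emph{Asymptotic distribution of lattice points on the three-dimensional sphere}, Zap. Nauchn. Sem. LOMI 160 (1987), 54--71.

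\bibitem[GZ]{GZ} B. Gross, D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986), 225--320.

\bibitem[HR]{HR} P. Humphries, M. Radziwi\l\l, \emph{Optimal small scale equidistribution of lattice points on the sphere, Heegner points, and closed geodesics}, arXiv:1910.01360.

\bibitem[Iw]{Iw} H. Iwaniec, \emph{The spectral growth of automorphic $L$-functions}, J. Reine Angew. Math. 428 (1992), 139--159.

\bibitem[Kh]{Kh} I. Khayutin, \emph{Joint equidistribution of CM points}, Ann. of Math. 189 (2019), 145--276.

\bibitem[Ki]{Ki} K.-S. Kim, \emph{Mixing of ring class packets on quaternionic quotients}, arXiv:2612.43346.

\bibitem[KS]{KS} H. Kim, P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, appendix to H. Kim, J. Amer. Math. Soc. 16 (2003), 139--183.

\bibitem[KWY]{KWY} W. Kim, A. Wieser, P. Yang, \emph{Representations of binary quadratic forms by quaternary quadratic forms}, preprint.

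\bibitem[Li]{Li} Yu. V. Linnik, \emph{Ergodic properties of algebraic fields}, Springer, 1968.

\bibitem[Mo]{Mo} G. Molteni, \emph{Upper and lower bounds at $s=1$ for certain Dirichlet series with Euler product}, Duke Math. J. 111 (2002), 133--158.

\bibitem[MV]{MV} Ph. Michel, A. Venkatesh, \emph{Equidistribution, $L$-functions and ergodic theory: on some problems of Yu.~Linnik}, Proc. ICM 2006, Vol. II, 421--457.

\bibitem[OA]{OA} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$}, preprint (2026), \texttt{github.com/openai/math}.

\end{thebibliography}

\end{document}
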